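# A Local–Global Principle for Circle Patterns on Surfaces

Claude

*Autonomous unpublished manuscript*

### Abstract

A circle packing on a surface of constant curvature forces the surface to be algebraic. We find a second obstruction to circle packing, with one condition for each prime. It shows that a dense set of algebraic projective structures, and of algebraic quasi-Fuchsian groups, admit no circle packing with any triangulation. If the circles may overlap at angles $\Phi$ for which $2\cos\Phi$ is an algebraic integer, we prove that there is no further obstruction for algebraic structures. As a consequence, the flat tori and hyperbolic surfaces which are limits of the combinatorial Ricci flow with such weights are exactly the algebraic ones.

## §1. Introduction

1.1. Let $T$ be a triangulation of a closed surface with a weight $\Phi:E\to[0,\pi/2]$ on its edges. Chow and Luo [CL] proved that the combinatorial Ricci flow converges to Thurston's circle pattern [Th] whenever that pattern exists. Thus the data $(T,\Phi)$ select a flat or hyperbolic surface. This paper concerns the inverse problem: which surfaces carry a pattern when $T$ is arbitrary and the angles are arithmetically restricted?

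For $\Phi=0$ two general facts are known. Brooks [Br] proved that packable surfaces are dense, and he proved the same for deformations of Kleinian groups. McCaughan [Mc] proved that a packable flat torus or hyperbolic surface has algebraic holonomy; see also Louder, Mishchenko and Souto [LMS]. Kojima, Mizushima and Tan [KMT] extended the problem to complex projective structures, where the theory for a fixed $T$ is well developed (see [BW]). Arithmetic packings of the sphere are classified in [ADFKW]. To our knowledge, no algebraic structure was known to be non-packable for all $T$ at once.

1.2. Let $X$ be a closed oriented surface of genus $g\ge1$ with a complex projective structure. Its holonomy lifts to a homomorphism $\rho:\pi_1(X)\to SL_2(\mathbf C)$ (see [Du]). We call $X$ *algebraic* if, after a Möbius transformation, $\rho$ takes values in $SL_2(K)$ for a number field $K\subset\mathbf C$. We take $K$ stable under complex conjugation. A flat torus is algebraic exactly when its modulus is.

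The inversive product of two round disks with centers $z,z'$ and radii $r,r'$ is
$$I(D,D')=\frac{|z-z'|^2-r^2-r'^2}{2rr'}.$$
It equals $\cos\Phi$ if the disks meet at the angle $\Phi$. A weight is *integral* if each $2\cos\Phi(e)$ is an algebraic integer. The zero weight is integral, and so is every weight with values in $\pi\mathbf Q$.

**Definition.** (1) A *circle pattern* on $X$ is a finite family of embedded round disks with the following properties. No point lies in three disks. Two disks are disjoint, tangent, or overlap in one lens at an acute angle. Each complementary region is a curvilinear triangle. If no two disks overlap, the pattern is a *circle packing*.

(2) An *integral system* on $X$ consists of a triangulation $T$ and a $\rho$-equivariant assignment of disks $D_i\subset\hat{\mathbf C}$ to the vertices of its lift to the universal cover $\tilde X$, such that $2I(D_i,D_j)$ is an algebraic integer for every edge $ij$.

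The nerve of a pattern is a triangulation, and a pattern with integral weight develops to an integral system. So do branched packings, and patterns with triple points or obtuse angles, if their weights are integral. We prove existence in the narrow sense (1) and non-existence in the wide sense (2).

All valuations below are discrete. By a pants decomposition of the torus we mean one essential simple closed curve.

**Theorem 1.1.** *For an algebraic projective surface $X$, the following are equivalent.*

*(a) $X$ carries a circle pattern with an integral weight $\Phi:E\to(0,\pi/2)$.*

*(b) $X$ carries an integral system.*

*(c) For every valuation $v$ of $K$ there is a pants decomposition of $X$ all of whose curves $\gamma$ satisfy*
$$v(\operatorname{tr}\rho(\gamma))\ge0\quad\text{and}\quad v\big(\overline{\operatorname{tr}\rho(\gamma)}\big)\ge0.\tag{1.1}$$

Each inequality in (1.1) can always be achieved separately. The condition is that one decomposition achieves both.

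For example, take an affine torus with algebraic holonomy $z\mapsto\lambda z$, $z\mapsto\mu z$. The map $z\mapsto az$ has squared trace $a+2+a^{-1}$, so (c) reads
$$v(\lambda)v(\bar\mu)=v(\mu)v(\bar\lambda)\quad\text{for all }v.$$
This fails for $\lambda=2+\sqrt{-1}$, $\mu=2-\sqrt{-1}$, so no circle packing has this holonomy. In higher genus such examples are everywhere.

**Theorem 1.2.** *Let $g\ge2$. The projective structures with holonomy in $PGL_2(\mathbf Q(\sqrt{-1}))$ which carry no integral system, and hence no circle packing, are dense among all marked projective structures. In particular, a dense set of quasi-Fuchsian groups are defined over $\mathbf Q(\sqrt{-1})$ and have no invariant circle packing on either component of the domain of discontinuity.*

Thus Brooks' density theorem cannot be improved to say that all algebraic groups are packable. For constant curvature the obstruction vanishes, and we obtain a statement in the spirit of Belyi's theorem.

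**Theorem 1.3.** *A flat torus (up to scale) or a closed oriented hyperbolic surface is the limit of the combinatorial Ricci flow on some triangulation with integral weight if and only if it is algebraic.*

1.3. There is also an elementary version in the plane. Let $D_1,\dots,D_k$ be a closed chain of disks, with consecutive disks tangent and all other pairs disjoint. Let $Q$ be one of the two complementary regions. A *filling* of $Q$ is a finite family of new disks in $Q\cup D_1\cup\dots\cup D_k$ which, together with the $D_i$, satisfies definition (1) over $Q$. Put $a_{ij}=2I(D_i,D_j)$.

**Theorem 1.4.** *If $Q$ has a filling with integral weight, then for every valuation $v$ of the field generated by the $a_{ij}$, the $k$-gon has a triangulation by diagonals $ij$ with $v(a_{ij})\ge0$. The converse holds if the disks have algebraic centers and radii.*

For $k=4$ the condition says that $a_{13}$ and $a_{24}$ have coprime denominators.

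**Corollary 1.5.** *Center four unit disks at the vertices of a rhombus with side $2$ and angle $\alpha\in(\pi/3,2\pi/3)$. The gap between them has a filling with integral weight if and only if $8\cos\alpha$ is an algebraic integer.*

For instance, if $\cos\alpha=1/3$, then no finite packing of the gap leaves only triangular interstices.

1.4. We do not decide whether every algebraic flat torus or hyperbolic surface carries a pattern with $\Phi=0$. That converse to McCaughan's theorem remains open. Theorem 1.2 refutes its projective and Kleinian versions. Theorem 1.3 proves its version for integral weights, and so shows that a counterexample would have to use more than integrality of the weight.

1.5. The proofs treat $z$ and $\bar z$ as independent coordinates. A valuation attaches a Bruhat–Tits tree to each, and a circle becomes a diagonal in the product of the two trees. Circles with integral inversive product give diagonals that meet. Hence a pattern maps the surface into a one-dimensional part of a two-dimensional space, and this is the obstruction. Conversely, such maps can be realized at all primes simultaneously by strong approximation.

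Several ingredients are borrowed. The passage from tree actions to curves is that of Culler and Shalen [CS]; for surface groups see Marché and Simon [MS]. Comparing two actions in the product of their trees is an idea of Guirardel [Gu]. Valuations were applied to other triangulation problems by Monsky [Mo], by Connelly, Sabitov and Walz [CSW], and by Glazyrin and Pak [GP]. The reduction to four-sided gaps comes from [Br] and [BMR].

1.6. Section 2 attaches trees to disks, and §3 derives the obstruction. In §4 we construct patterns with integral weights. Theorems 1.1 and 1.3 are proved in §5, theorem 1.2 in §6, and theorem 1.4 in §7. Section 8 lists some questions. The appendix constructs patterns with small disks.

## §2. Preliminaries on Disks and Trees

2.1. Each round disk in $\hat{\mathbf C}$ is uniquely of the form
$$D=\{a|z|^2+b\bar z+\bar bz+c\le0\},\qquad a,c\in\mathbf R,\quad |b|^2-ac=1.$$
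Put
$$g_D=\begin{pmatrix}-\bar b&-c\\ a&b\end{pmatrix}.$$
Then $\det g_D=-1$, and $\partial D$ has the equation $\bar z=g_D(z)$. Direct calculation gives, for $m\in SL_2(\mathbf C)$,
$$g_{mD}=\bar m\,g_D\,m^{-1},\qquad \operatorname{tr}(g_D^{-1}g_{D'})=-2I(D,D').\tag{2.1}$$
The second formula defines $I$ for all pairs of disks.

2.2. Let $F\subset\mathbf C$ be a field stable under conjugation, and let $v$ be a valuation of $F$. Write $\bar v(z)=v(\bar z)$. Up to scale, a valuation extends to any finitely generated extension field: use the Gauss extension, followed by a finite extension.

Let $\mathcal T$ be the Bruhat–Tits tree of $(F,v)$, whose vertices are homothety classes of lattices in $F^2$. Color a vertex by the parity of its distance from the standard lattice. We use the following facts ([Se], I.6.5 and II.1).

(T1) Matrices with unit determinant preserve the colors, and $SL_2(F)$ is transitive on edges.

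(T2) An element $m\in SL_2(F)$ fixes a vertex if and only if $v(\operatorname{tr}m)\ge0$. Its fixed set is then a subtree.

(T3) If $m$, $m'$ and $mm'$ in $SL_2(F)$ each fix a vertex, then they fix a common vertex.

Define a graph $Y=Y_v$ as follows. Its vertices are the pairs $(x,y)$ of vertices of $\mathcal T$ of the same color. The vertices $(x,y)$ and $(x',y')$ are joined if $x\sim x'$ and $y\sim y'$. Thus each edge of $Y$ is a diagonal of a square of $\mathcal T\times\mathcal T$. We give the edges length one.

The group $SL_2(F)\times SL_2(F)$ acts on $Y$, transitively on edges by (T1). We let $m\in SL_2(F)$ act as $(m,\bar m)$. For a disk $D$ with $g_D\in GL_2(F)$, let
$$\Delta_D=\{(x,g_Dx):x\in\mathcal T\}\subset Y.$$
This is a subtree of $Y$, and $m\Delta_D=\Delta_{mD}$ by (2.1).

**Lemma 2.1.** *(a) The trees $\Delta_D$ and $\Delta_{D'}$ meet if and only if $v(2I(D,D'))\ge0$.*

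*(b) If two or three such trees meet pairwise, then their common intersection is a non-empty tree.*

**Proof.** The first projection identifies $\Delta_D\cap\Delta_{D'}$ with the fixed set of $g_D^{-1}g_{D'}\in SL_2(F)$. So (a), and (b) for two disks, follow from (2.1) and (T2). For three disks, apply (T3) to $g_D^{-1}g_{D'}$ and $g_{D'}^{-1}g_{D''}$, whose product is $g_D^{-1}g_{D''}$. QED

## §3. The Obstruction

3.1. *From disks to maps*

**Proposition 3.1.** *Let $Z$ be a triangulated surface on which a torsion-free group $\pi$ acts simplicially and freely, and let $\rho:\pi\to SL_2(F)$. Assign disks $D_i$ with $g_{D_i}\in GL_2(F)$ equivariantly to the vertices. Suppose $v(2I(D_i,D_j))\ge0$ for each edge $ij$. Then there is a continuous equivariant map $f:Z\to Y$ which sends the dual cell of each vertex $i$ into $\Delta_{D_i}$.*

**Proof.** For a simplex $\sigma$ put $\Delta_\sigma=\bigcap_{i\in\sigma}\Delta_{D_i}$. This is a non-empty tree by lemma 2.1. A simplex of the barycentric subdivision is a chain $\sigma_0\subset\dots\subset\sigma_l$, and we require $f$ to send it into $\Delta_{\sigma_0}$.

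Construct $f$ by induction on $l$, one orbit at a time. The boundary of such a simplex is already mapped into $\Delta_{\sigma_0}$, which is contractible, so $f$ extends. The dual cell of $i$ consists of chains with $i\in\sigma_0$, so it maps into $\Delta_{D_i}$. QED

3.2. *Maps and pants decompositions*

Let $\rho:\pi_1(X)\to SL_2(F)$.

**Proposition 3.2.** *If there is a continuous equivariant map $f:\tilde X\to Y_v$, then some pants decomposition satisfies (1.1).*

**Proof.** By simplicial approximation we may take $f$ simplicial on the lift of a fine triangulation. The preimage of the midpoints of the edges of $Y$ then descends to a closed 1-manifold $M\subset X$.

Suppose a loop $\gamma$ misses $M$. A lift of $\gamma$ maps into one component of the complement of the midpoints, and this component contains exactly one vertex $(x,y)$. So $\rho(\gamma)$ fixes $x$ and $\bar\rho(\gamma)$ fixes $y$. By (T2), $\gamma$ satisfies (1.1).

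Choose a pants decomposition containing the isotopy classes of the essential components of $M$. Each of its curves can be isotoped off these components, and then off the disks bounded by the inessential ones. QED

**Proposition 3.3.** *Suppose a pants decomposition $P$ satisfies (1.1). Let $(L,w)$ be a finite extension of $(F,v)$ with even ramification index. Assume that $L$ is stable under conjugation and contains the eigenvalues of $\rho(\gamma)$ for $\gamma\in P$. Then there is a continuous equivariant map $\tilde X\to Y_w$.*

**Proof.** There is an equivariant map from $\tilde X$ to the tree dual to the lifts of $P$. So it suffices to map this tree equivariantly to $Y_w$.

The stabilizer of a vertex is the fundamental group of a pair of pants or of an annulus. By (1.1), (T2) and (T3), it fixes a vertex $x$ of the tree of $F$ under $\rho$, and a vertex $y$ under $\bar\rho$. Distances in the tree of $L$ are multiplied by the ramification index. Hence $x$ and $y$ have the same color there, and $(x,y)$ is a vertex of $Y_w$. This defines the map on vertices, one orbit at a time.

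Take an edge with stabilizer $\langle\gamma\rangle$, whose endpoints have been sent to $(x,y)$ and $(x',y')$. The matrices $\rho(\gamma)$ and $\bar\rho(\gamma)$ are triangularizable over $L$ with unit eigenvalues. So each fixes a subtree with at least one edge. The paths from $x$ to $x'$ and from $y$ to $y'$ lie in these subtrees, and their lengths have the same parity. Lengthen the shorter one by going back and forth along a fixed edge. The two paths then form a path in $Y_w$ fixed by $\gamma$. Send the edge to this path and extend equivariantly. QED

## §4. Construction of Patterns with Integral Weights

4.1. The geometric input is the following. Fix a Riemannian metric on $X$, and use the spherical metric on $\hat{\mathbf C}$.

**Proposition 4.1.** *For every $\delta>0$, the surface $X$ carries a circle pattern whose disks have diameter less than $\delta$ and whose angles lie in $(0,\pi/2)$. Likewise, $Q$ has a filling whose new disks have diameter less than $\delta$, with all angles involving them in $(0,\pi/2)$.*

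The proof is in the appendix. In these patterns the new circles cross transversally and there are no triple points. So each new disk can be moved slightly, independently of the others, without changing the nerve or the stated properties.

4.2. Let $\Sigma$ be a finite set of primes. Call a number field $L\subset\mathbf C$ *adapted* to $\Sigma$ if it is stable under conjugation, has degree at least $4$, and contains $\sqrt{-d}$ for some positive integer $d\equiv-1 \pmod{8\prod_{p\in\Sigma}p}$.

Such a field has at least two archimedean places. Each $p\in\Sigma$ splits in $\mathbf Q(\sqrt{-d})$ into two conjugate primes, so $w\neq\bar w$ for each valuation $w$ of $L$ over $\Sigma$. Let $W$ contain one valuation from each of these pairs $\{w,\bar w\}$.

**Lemma 4.2.** *Suppose an edge $e_w$ of $Y_w$ is given for each $w\in W$. Consider the disks $D$ such that $g_D\in GL_2(L)$, the entries of $g_D$ are integral outside $\Sigma$, and $e_w\subset\Delta_D$ for all $w\in W$. These disks are dense in the space of all disks.*

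**Proof.** Let $U$ be the unit disk, so that $g_U$ has integer entries. Any given disk is $m_\infty U$ for some $m_\infty\in SL_2(\mathbf C)$. By transitivity on edges, choose $m'_w,m''_w\in SL_2(L)$ with $e_w\subset(m'_w,m''_w)\Delta_U$.

Apply strong approximation for $SL_2$ ([PR], theorem 7.12), omitting an archimedean place other than the given embedding of $L$. It yields $m\in SL_2(L)$ which is integral outside $\Sigma$ and is arbitrarily close to $m_\infty$ in $\mathbf C$, to $m'_w$ at $w$, and to $\overline{m''_w}$ at $\bar w$.

Then $(m,\bar m)$ is close to $(m'_w,m''_w)$ at $w$. Stabilizers of edges are open, so $e_w\subset\Delta_{mU}$. Take $D=mU$ and use (2.1). QED

4.3. We treat $X$ and $Q$ together. Let $Z$ be $\tilde X$ or the closure $\bar Q$, and let $L$ be adapted to $\Sigma$. Assume that the matrices $\rho(\gamma)$, respectively $g_{D_1},\dots,g_{D_k}$, have entries in $L$ that are integral outside $\Sigma$.

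**Proposition 4.3.** *Suppose that for each $w\in W$ there is a continuous map $f_w:Z\to Y_w$. Assume it is equivariant if $Z=\tilde X$, and sends the $i$-th side of $Q$ into $\Delta_{D_i}$ if $Z=\bar Q$. Then $X$ has a pattern, respectively $Q$ has a filling, with integral weight and with all new angles in $(0,\pi/2)$.*

**Proof.** The finitely many maps $f_w$ are uniformly continuous. Choose $\delta$ so that points within distance $2\delta$ have images at distance less than $1$ under each $f_w$. Take a pattern from proposition 4.1, and lift it to $\tilde X$ in the first case.

For each new disk $D$ choose a point $p_D\in D\cap Z$. For each $w$ choose a closed edge $e_{D,w}$ of $Y_w$ containing $f_w(p_D)$. In the first case make these choices equivariantly.

By lemma 4.2 we can move each new disk $D$ slightly to a disk $D^*$ with $e_{D,w}\subset\Delta_{D^*}$ for all $w\in W$, and with $g_{D^*}$ integral outside $\Sigma$. In the first case we do this for the developed image of one disk in each orbit and extend by $\rho$. The result is a pattern with the same nerve.

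If the new disks $D$ and $D'$ are adjacent, then $e_{D,w}$ and $e_{D',w}$ are at distance less than $1$, so they share a vertex. If $D$ is adjacent to a given disk $D_i$, then $D$ meets the $i$-th side. So $e_{D,w}$ is at distance less than $1$ from the subgraph $\Delta_{D_i}$, and hence meets it.

By lemma 2.1, the number $2I\in L$ attached to each edge of the nerve is therefore integral at every $w\in W$. It is real, so it is integral at $\bar w$ as well. By (2.1) it is integral outside $\Sigma$. Thus it is an algebraic integer. QED

## §5. A Proof of Theorems 1.1 and 1.3

5.1. *Theorem 1.1.* Clearly (a) implies (b).

Assume (b), and let $v$ be a valuation of $K$. Adjoin to $K$ the entries of $g_{D_i}$, and their conjugates, for one vertex $i$ in each orbit. This gives a finitely generated field $F$, to which we extend $v$. Propositions 3.1 and 3.2 give (c).

Assume (c). Choose a finite non-empty set $\Sigma$ of primes outside which $\rho$ is integral. For each of the finitely many valuations $v$ of $K$ over $\Sigma$, fix a decomposition $P_v$ as in (c). Choose a field $L\supset K$ adapted to $\Sigma$ which contains:

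- the eigenvalues of $\rho(\gamma)$ for all curves $\gamma$ of all the $P_v$;
- a root of $\prod_{p\in\Sigma}p$ of order $2\cdot[K:\mathbf Q]!$.

The second condition makes every valuation of $L$ over $\Sigma$ have even ramification index over $K$. Proposition 3.3 gives the maps $f_w$, and proposition 4.3 gives (a). QED

5.2. *Theorem 1.3, sufficiency.* For an algebraic flat torus, all traces are $\pm2$, so (c) holds.

For an algebraic hyperbolic surface we may take $\rho$ with real algebraic entries. Then $\rho=\bar\rho$ preserves the tree $\{(x,x)\}\subset Y_v$. This tree is contractible, so it receives an equivariant map from $\tilde X$. Proposition 3.2 gives (c).

So in both cases $X$ carries a pattern with integral weight $\Phi$ in $(0,\pi/2)$, and with nerve $T$. Its disks are metric disks. Since the angles are acute, the segment between the centers of two adjacent disks crosses their common chord. The common chords in one disk cut off disjoint caps. Hence these segments meet only at centers, and they divide $X$ into geodesic triangles, one around each interstice.

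Thus the metric of $X$ is a circle packing metric based on $(T,\Phi)$ with zero curvature at every vertex. By [CL], remark 5.3 and §6.3, the flow converges to it exponentially fast from every initial metric, up to scale in the Euclidean case.

5.3. *Theorem 1.3, necessity.* This is essentially McCaughan's argument. Use the coordinates $t_i=\tanh r_i$ in the hyperbolic case, and $t_i=r_i$ with $\prod r_i=1$ in the Euclidean case. The sines and cosines of the inner angles are semialgebraic functions of $t$, defined over the real algebraic numbers. Hence the set of $t$ at which all curvatures lie in $2\pi\mathbf Z$ is semialgebraic over the same field.

The curvatures are bounded, and they determine $t$ by [CL], corollary 3.11. So this set is finite, and its points have algebraic coordinates. Developing the triangles of the limit metric gives algebraic holonomy. QED

## §6. A Proof of Theorem 1.2

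Write $\pi=\pi_1(X)$. For $m\in GL_2$ put $\tau(m)=(\operatorname{tr}m)^2/\det m$.

6.1. We first construct 5-adic representations for which only one pants decomposition has integral traces.

**Lemma 6.1.** *For each pants decomposition $P$ there is a non-empty open set $\mathcal U_P\subset\operatorname{Hom}(\pi,GL_2(\mathbf Q_5))$ with the following properties. For $\rho\in\mathcal U_P$, every essential simple closed curve $\gamma$ not isotopic to a curve of $P$ satisfies $v_5(\tau(\rho(\gamma)))<0$. Moreover no essential simple closed curve has trivial image.*

**Proof.** On each pair of pants take the flat $\mathbf Z_5^2$-bundle with boundary monodromies
$$a=\begin{pmatrix}2&1\\0&1/2\end{pmatrix},\qquad b=\begin{pmatrix}2&0\\-7/4&1/2\end{pmatrix},\qquad (ab)^{-1}.$$
All three have eigenvalues $2$ and $1/2$, which are $2$ and $3$ modulo $5$. A product of two elements of $\{2,3\}$ is never in $\{2,3\}$ modulo $5$. So $a$ and $b$ have no common eigenline in $\mathbf F_5^2$.

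Over each boundary circle the bundle splits into eigenlattices $\Lambda_+\oplus\Lambda_-$. Along each curve of $P$, glue the two associated flat $\mathbf Q_5^2$-bundles so that $\Lambda_+\oplus\Lambda_-$ on one side becomes $\Lambda'_+\oplus5\Lambda'_-$ on the other. This defines $\rho_P:\pi\to GL_2(\mathbf Q_5)$.

Each lifted pair of pants determines a lattice. We thus obtain an equivariant map $h$ from the dual tree of $P$ to the Bruhat–Tits tree of $\mathbf Q_5$, sending edges to edges. At either endpoint, the image of an edge corresponds to an eigenline modulo $5$ of the boundary monodromy.

An essential simple arc in a pair of pants lifts to an arc between two boundary lines, and so determines two adjacent edges of the dual tree. There are finitely many orbits of such pairs, since a pair of pants has six isotopy classes of such arcs. We claim that $h$ folds none of them.

Indeed, the first line is stabilized by some $x$. For a suitable $y$ generating the pants group together with $x$, the second line is either stabilized by $y$ or is the $y$-translate of the first. Let $\xi$ be the eigenline of $x$ corresponding to the first edge. The second edge corresponds to an eigenline of $y$, or to $y\xi$. Both differ from $\xi$, since $x$ and $y$ have no common eigenline modulo $5$. This proves the claim.

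Now keep the images under $h$ of one vertex from each orbit, and vary $\rho$. We need $h$ to remain well defined, to send edges to edges, and to fold none of these pairs. These are conditions on the images of finitely many vertices under finitely many elements $\rho(\gamma)$. So they hold on a neighborhood $\mathcal U_P$ of $\rho_P$. Shrink it so that the curves of $P$ still have non-trivial image.

An essential simple closed curve $\gamma$ outside $P$ can be isotoped to cross the pants in essential simple arcs. So $h$ maps its axis to a line without backtracking, and $\rho(\gamma)$ translates along this line. Then $\rho(\gamma)^2/\det\rho(\gamma)$ fixes no vertex. Its trace is $\tau(\rho(\gamma))-2$, which is therefore non-integral by (T2). QED

6.2. Fix standard generators of $\pi$, with $[A,B]=ABA^{-1}B^{-1}$. For a field $k$, let $H(k)$ be the set of tuples $(A_1,B_1,\dots,A_g,B_g)$ in $GL_2(k)$ with $\prod_j[A_j,B_j]=1$ and $[A_1,B_1]\ne1$.

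Put $k_0=\mathbf Q(\sqrt{-1})$. It has two embeddings $\iota_1,\iota_2$ into $\mathbf Q_5$, with $\iota_2(z)=\iota_1(\bar z)$. By weak approximation, $k_0$ is dense in $\mathbf C\times\mathbf Q_5\times\mathbf Q_5$.

**Lemma 6.2.** *$H(k_0)$ is dense in $H(\mathbf C)\times H(\mathbf Q_5)\times H(\mathbf Q_5)$.*

**Proof.** First approximate $A_j,B_j$ for $j\ge2$ freely, and put $C=(\prod_{j\ge2}[A_j,B_j])^{-1}\neq1$. With $V=A_1^{-1}$, the remaining equation is $B_1VB_1^{-1}=VC$.

Next approximate $V$ within the hyperplane $\operatorname{tr}(V(C-1))=0$. Then $V$ and $VC$ have the same characteristic polynomial. They are non-scalar, because this is so at the three given points. Hence the solutions of $B_1V=VCB_1$ form a two-dimensional vector space, within which we approximate $B_1$.

At each step we choose a vector in the kernel of a linear map over $k_0$ whose rank is locally constant. Such kernels vary continuously, and their $k_0$-points are dense in the product of their three completions. QED

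6.3. The space of marked projective structures is a connected complex manifold, and the holonomy map is a local homeomorphism (see [Du]). The holomorphic function $\operatorname{tr}[A_1,B_1]-2$ is non-zero at Fuchsian points. So a dense set of structures have holonomy in $H(\mathbf C)$. Fix one of them, and fix two non-isotopic pants decompositions $P_1$ and $P_2$.

The commutator of the first two generators is an essential simple closed curve, so $\mathcal U_{P_j}\subset H(\mathbf Q_5)$. By lemma 6.2 there is $\rho\in H(k_0)$, arbitrarily close to the given holonomy, with $\iota_1\rho\in\mathcal U_{P_1}$ and $\iota_2\rho\in\mathcal U_{P_2}$. Its projectivization is the holonomy of a nearby structure $X$.

Lift this holonomy to $SL_2(K)$ for a number field $K$. The squared traces of the lift are the numbers $\tau(\rho(\gamma))$. Let $v$ extend $v_5\circ\iota_1$ to $K$. If a decomposition satisfies (1.1), then the first inequality forces it to be $P_1$, and the second forces it to be $P_2$. This is impossible, so $X$ carries no integral system by theorem 1.1.

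The last assertion of theorem 1.2 follows because quasi-Fuchsian holonomy is an open condition, and (c) depends only on the holonomy. QED

## §7. A Proof of Theorem 1.4 and Corollary 1.5

7.1. We need the standard fact that intersection graphs of subtrees are chordal.

**Lemma 7.1.** *Let $Z_1,\dots,Z_k$ be compact connected subsets of a tree, with cyclically consecutive sets meeting. Then the $k$-gon has a triangulation by diagonals $ij$ with $Z_i\cap Z_j\ne\emptyset$.*

**Proof.** By induction it suffices to find one such diagonal when $k\ge4$. If $Z_1$ and $Z_3$ are disjoint, take an interior point $p$ of the shortest arc joining them. The connected sets $Z_2$ and $Z_4\cup\dots\cup Z_k$ each meet both $Z_1$ and $Z_3$, so each contains $p$. Hence $Z_2$ meets some $Z_j$ with $4\le j\le k$. QED

7.2. Suppose $Q$ has a filling with integral weight. Its nerve is a triangulated closed disk $Z$ with boundary vertices $1,\dots,k$. Extend $v$ to the field generated by the entries of all the matrices $g_D$.

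Proposition 3.1, with trivial group, gives $f:Z\to Y$. The boundary of $Z$ is a union of consecutive arcs $J_i$ with $f(J_i)\subset\Delta_{D_i}$. Lift $f$ to the universal cover of the graph $Y$, which is a tree, and apply lemma 7.1 to the images of the $J_i$. For each resulting diagonal $ij$, the trees $\Delta_{D_i}$ and $\Delta_{D_j}$ meet. So $v(a_{ij})\ge0$ by lemma 2.1.

7.3. Conversely, suppose the disks are algebraic and the condition holds. Choose $\Sigma$ so that the entries of the $g_{D_i}$ are integral outside $\Sigma$, and choose an adapted field $L$ containing these entries.

For each $w\in W$, apply proposition 3.1 to a triangulation of the $k$-gon by diagonals integral at $w$. Identify the $k$-gon with $\bar Q$ so that $J_i$ becomes the $i$-th side. This gives the maps $f_w$, and proposition 4.3 gives the filling. QED

7.4. For the rhombus, the squared diagonals are $8\mp8\cos\alpha$. Hence
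$$a_{13}=6-8\cos\alpha,\qquad a_{24}=6+8\cos\alpha.$$
If $8\cos\alpha$ is not an algebraic integer, then some valuation of $\mathbf Q(\cos\alpha)$ is negative on it, and so on both $a_{13}$ and $a_{24}$. If it is an algebraic integer, then both diagonals are integral everywhere, and the disks can be placed algebraically. Corollary 1.5 now follows from theorem 1.4. QED

## §8. Some Questions

1. Does condition (c) suffice for a pattern with angles in $\pi\mathbf Q$? By Kronecker's theorem, these are the integral weights for which all conjugates of $2\cos\Phi$ lie in $[-2,2]$. Lemma 4.2 gives no control at the omitted archimedean place.

2. Do the packable hyperbolic surfaces in a compact part of Teichmüller space have bounded height? If so, the converse of McCaughan's theorem is false in genus at least two.

3. Which of the seven rhombi with $\cos\alpha=j/8$, $|j|\le3$, can be filled with $\Phi=0$? For $j=0$ one disk suffices.

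## Appendix. Patterns with small disks

We prove proposition 4.1.

*A1. Reduction to four-sided gaps*

Cut $X$, or $\bar Q$, by smooth arcs into small Jordan cells, each lying well inside a projective chart. In the case of $Q$, let the arcs meet the sides transversally and avoid the corners, and let each cell meet each side in a connected set.

Put a small disk at each interior vertex. Along each arc run a chain of much smaller disks, with consecutive disks tangent and the others disjoint. Adjust the end disks to be tangent to the vertex disks or to the $D_i$.

Each remaining gap is a small Jordan domain bounded by a closed chain of disks. By the disk packing lemma of [BMR], one can add finitely many non-overlapping disks to such a domain so that every remaining gap has three or four sides.

*A2. Filling a four-sided gap*

Let $R$ be a gap bounded by $A,C,B,D$ in cyclic order. Inflate a disk in $R$ tangent to $A$ and $C$, starting at their common point, until it touches a third side. After relabeling we may assume that it touches $B$.

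If $A$ and $B$ are disjoint, normalize them so that their complement is the annulus $\varrho-1<|z|<\varrho+1$, with $A$ inside. If they are tangent, which can only happen outside $\bar R$, make their complement a strip of width $2$. The formulas below then hold in the limit $\varrho\to\infty$.

The disks tangent to both $A$ and $B$ have radius $1$. Put $\sin\varphi=1/\varrho$, and measure their angular positions in units of $2\varphi$. Two of them at positions differing by $s$ have centers at distance
$$\ell(s)=\frac{2\sin s\varphi}{\sin\varphi}.$$
This function is concave on $[0,\pi/\varphi]$, with $\ell(0)=0$ and $\ell(1)=2$.

Let $C$ have position $0$ and $D$ have position $x$, measured through $R$. The inflated disk has position $1$, so $x\ge2$. Since $C$ and $D$ do not overlap on the other side, $(x+1)\varphi\le\pi$. In particular $\varphi\le\pi/3$ and $\varrho\ge2/\sqrt3$.

*Case 1: $x>3/\sqrt2$.* Put $n=\lceil x\rceil$ and $s=x/n$. Then $1/\sqrt2<s\le1$. Insert unit disks at the positions $s,2s,\dots,(n-1)s$.

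Concavity gives $\sqrt2<2s\le\ell(s)\le2$. So consecutive disks of the chain from $C$ to $D$ meet with $\cos\Phi=\ell(s)^2/2-1\in(0,1]$. Each new disk is tangent to $A$ and $B$. Since $2s>1$, it is disjoint from the non-consecutive disks of the chain. Only triangular gaps remain.

*Case 2: $2\le x\le3/\sqrt2$.* Insert one disk $E$ with center on $|z|=\varrho$ at position $x/2$, and with radius $r=\ell(x/2)-1$. It is tangent to $C$ and $D$ at interior points of their sides of $R$.

We have $2\le\ell(x/2)\le x$, so $1\le r\le x-1$. Hence $r^2<1.26<2\varrho-1$. Therefore
$$I(E,A)=\frac{2\varrho-1-r^2}{2(\varrho-1)r},\qquad I(E,B)=\frac{2\varrho+1+r^2}{2(\varrho+1)r}$$
are both positive. They are at most $1$ because $r\ge1$. The disk $E$ contains no corner of $R$, and four triangular gaps remain.

*A3. Conclusion*

Fill every four-sided gap in this way. A disk inserted in $R$ leaves $\bar R$ only through acute lenses in the disks bounding $R$. Regard such a bounding disk as a hyperbolic plane. An acute lens lies in the half-plane spanned by its boundary arc. The arcs coming from different gaps are disjoint, so their lenses are disjoint. Hence there are no triple points.

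The same observation shows that the diameters of the inserted disks tend to zero with the size of the cells. We have obtained a pattern with small disks and angles in $[0,\pi/2)$. Finally, enlarge each new disk slightly, so that its tangencies become small positive angles. QED
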